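\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\fr}{\mathrm{free}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}

\begin{document}
\title{Wetting of gradient fields:\\ continuity of the transition and exponential mixing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a gradient interface with convex interaction above a hard wall, in any dimension $d\ge2$. The wall potential is only required to have no energy barrier. This covers $\delta$-pinning, square wells, and the usual short-range and van der Waals binding potentials. We prove that the wetting transition is never of first order: the interface is delocalized whenever the wall free energy vanishes, in particular at the critical point. In the whole partial wetting regime there is a unique Gibbs measure of slow growth, and it is exponentially mixing. We also rule out prewetting transitions. The main tool is an inequality showing that the force exerted by the wall controls the influence of boundary conditions.
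\end{abstract}

\section{Introduction and results}

\subsection{The model}

An interface attracted by a wall either stays bound to it or is driven away by entropic repulsion. Two basic questions about this transition are whether it is continuous, and whether the bound interface has a finite correlation length. We answer both for a large class of effective interface models.

Let $d\ge2$, let $|x|$ be the sup-norm on $\mathbb Z^d$, and set $\Lambda_L=\{|x|\le L\}$ and $S_L=\{|x|=L\}$. The interaction $V:\mathbb R\to[0,\infty)$ is even and convex, with $V(0)=0$. We assume that, for some $p\ge1$, the ratio $V(t)/|t|^p$ stays bounded away from $0$ and $\infty$ as $|t|\to\infty$. Neither smoothness nor strict convexity is required, so $V(t)=t^2$, $|t|$ and $t^4$ are all allowed.

A \emph{wall} is a measure on $[0,\infty)$ of the form
\[
\nu(dt)=w(t)\,dt+\eta\,\delta_0(dt),
\]
where $\eta\ge0$, the function $w\ge0$ is bounded, and $w(t)\to1$ as $t\to\infty$. The binding potential is $U=-\log w$, and $\eta$ rewards contacts. Given a boundary condition $b\ge0$, we set $\ph=b$ outside $\Lambda_L$ and define
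\[
\mu^b_L(d\ph)=\frac{e^{-H(\ph)}}{Z^b_L}\prod_{x\in\Lambda_L}\nu(d\ph_x),
\qquad H(\ph)=\sum_{\{x,y\}}V(\ph_x-\ph_y),
\]
the sum being over nearest-neighbor edges meeting $\Lambda_L$. Gibbs measures are the probability measures on $[0,\infty)^{\mathbb Z^d}$ with these conditional distributions.

\begin{definition}
The wall is \emph{barrier-free} if there is $a\in[0,\infty]$ such that $w$ is nondecreasing on $[0,a]$ and nonincreasing on $[a,\infty)$, with $a=0$ if $\eta>0$.
\end{definition}

In other words, $U$ has at most one well and no hump, but its shape is otherwise arbitrary. The standard examples are:
\begin{itemize}
\item $\delta$-pinning: $w=1$, $\eta=e^s$;
\item the square well: $U=-s\one_{[0,1]}$, $s\ge0$;
\item short-range forces: $U(t)=e^{-2\alpha t}-se^{-\alpha t}$, $s\ge0$;
\item van der Waals forces: $U(t)=(1+t)^{-3}-s(1+t)^{-2}$, $s\ge0$.
\end{itemize}

Let $Z_L^{\fr}$ be the partition function with zero boundary condition and with $\nu$ replaced by Lebesgue measure on $\mathbb R$. The wall free energy is
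\[
f=f(\nu)=\lim_{L\to\infty}|\Lambda_L|^{-1}\log\bigl(Z^0_L/Z^{\fr}_L\bigr).
\]
By Lemma~\ref{lem:free} below, it exists, is nonnegative, and vanishes for the neutral hard wall $w=1$, $\eta=0$. The regimes $f>0$ and $f=0$ are called \emph{partial} and \emph{complete wetting}.

\subsection{Earlier results}

\subsubsection{Pinning without a wall}
For uniformly convex interactions and no positivity constraint, any pinning reward localizes the interface and makes covariances decay exponentially \cite{BB,DV,IV}. The proofs condition on the pinned set and use a random walk representation. In the presence of a wall, the conditional mean depends on the pinned set, and this argument no longer controls covariances.

\subsubsection{The wetting transition}
For Gaussian $\delta$-pinning, the threshold $\eta_c=\inf\{\eta:f>0\}$ vanishes when $d\ge3$ \cite{BDZ,CM} and is positive when $d=2$ \cite{CV}. For $V(t)=|t|$ it is positive in every dimension \cite{CV}. In the Gaussian case with $d=2$, Velenik \cite{Ve04} proved delocalization for $\eta<\eta_c$ and exponential decay of covariances for large $\eta$.

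The work closest to ours is \cite{Ve09}. There, the Gaussian interface is shown to be localized for all $\eta>\eta_c$, with bounds on its height in terms of the free energy. Exponential decay of covariances in that regime is left as an open problem. The lower bound on the height involves the free energy at $\alpha\eta$ with $\alpha>1$, which stays positive as $\eta\downarrow\eta_c$ when $\eta_c>0$.

\subsubsection{Order of the transition}
Mean-field theory predicts a continuous transition when $U$ has no barrier \cite{Di}. For $d=2$, fluctuations are expected to change the critical behavior \cite{BHL,FH}. In a model with height-dependent stiffness, it has been argued that they can even make the transition first order \cite{FJ}.

On the rigorous side, the case $d=1$ is well understood \cite{DGZ}. Giacomin and Lacoin \cite{GL} proved that the Gaussian square-well model has a transition of infinite order when $d\ge3$. They point out that, for $d=2$, the behavior at the critical point is undecided because the order of the transition is unknown. Integer-valued models behave differently: at low temperature they have first-order layering transitions inside the partial wetting regime \cite{La}.

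\subsubsection{Interface between two walls}
Mihailescu and Peled \cite{MP} recently proved uniqueness of the Gibbs measure for real heights confined to $[-1,1]$, for every even convex interaction. Their single-site measure is symmetric, log-concave and compactly supported. An attractive wall has none of these properties.

\subsection{New results}

The first theorem describes the complete wetting regime, including its boundary.

\begin{theorem}\label{thm:deloc}
Let $\nu$ be barrier-free with $f=0$. Then $\mu^0_L(\ph_0\le K)\to0$ as $L\to\infty$, for every $K$. In particular, there is no Gibbs measure.
\end{theorem}

The second describes the partial wetting regime.

\begin{theorem}\label{thm:mix}
Let $\nu$ be barrier-free with $f>0$. There exist $m,\gamma,C>0$ and a translation-invariant Gibbs measure $\mu$, under which $\ph_0$ has finite moments of all orders, such that the following holds. Let $L\ge1$, and let $G,G'$ be functions bounded by $1$ that depend only on the heights in $\Lambda_{L/4}$ and outside $\Lambda_L$, respectively.
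\begin{enumerate}
\item[(i)] $|\mu^0_L(G)-\mu(G)|\le Ce^{-mL}$.
\item[(ii)] $|\mu(GG')-\mu(G)\mu(G')|\le Ce^{-mL}$. Moreover, $0\le\Cov_\mu(\ph_0,\ph_x)\le Ce^{-m|x|}$ for all $x$.
\item[(iii)] If $G$ is monotone and $b\le\gamma L$ on $S_{L+1}$, then $|\mu^b_L(G)-\mu(G)|\le Ce^{-mL}$. Hence $\mu$ is the only Gibbs measure with $\limsup_{x\to\infty}\ph_x/|x|<\gamma$ almost surely.
\end{enumerate}
\end{theorem}

For Gaussian $\delta$-pinning, (ii) solves the open problem from \cite{Ve09} mentioned above.

Now let the attraction vary. Let $\Theta$ be a bounded nonincreasing function on $[0,\infty)$ that vanishes at infinity. Assume that $\nu_s=e^{s\Theta}\nu$ is barrier-free for all $s\ge s_0$, and that $f(\nu_{s_0})=0$. For $\delta$-pinning we take $\Theta=\one_{\{0\}}$ and $s_0=-\infty$. The four examples above are of this form. Set $s_c=\sup\{s\ge s_0:f(\nu_s)=0\}$ and assume $s_c<\infty$. For $s>s_c$, let $\mu_s$ be the measure given by Theorem~\ref{thm:mix}.

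\begin{corollary}\label{cor}
The wetting transition is continuous, in the following sense.
\begin{enumerate}
\item[(i)] The interface is delocalized at $s_c$, and $\ph_0\to\infty$ in $\mu_s$-probability as $s\downarrow s_c$.
\item[(ii)] The function $s\mapsto f(\nu_s)$ is $C^1$ on $(s_0,\infty)$. For $s>s_c$ its derivative is $\mu_s(\Theta(\ph_0))$, which tends to $0$ as $s\downarrow s_c$.
\item[(iii)] If $V$ has a Lipschitz derivative, then $\sum_x\Cov_{\mu_s}(\ph_0,\ph_x)\to\infty$ as $s\downarrow s_c$.
\end{enumerate}
\end{corollary}

Thus, for a convex interaction that does not depend on the height, first-order wetting requires a barrier in the bare potential. Fluctuations alone cannot produce it.

Finally, we move away from phase coexistence by adding a potential $\lambda\sum_x\ph_x$.

\begin{theorem}\label{thm:field}
Let $\nu$ be a wall, and let $I\subset(0,\infty)$ be an open interval. Assume that, for each $\lambda\in I$, the measure $e^{-\lambda t}\nu(dt)$ has the monotonicity property in the definition of a barrier-free wall. Then Theorem~\ref{thm:mix} holds for these single-site measures, with $\gamma\sqrt L$ in place of $\gamma L$ and $\sqrt{|x|}$ in place of $|x|$ in (iii). The Gibbs measure is weakly continuous in $\lambda\in I$.
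\end{theorem}

The hypothesis holds with $I=(0,\infty)$ in all four examples, so none of them has a prewetting transition.

\begin{remark}
The proofs start from a sum rule: in a translation-invariant state, the wall exerts no net force. Such identities are familiar in the physics literature \cite{MW}. We show that, without a barrier, any upward perturbation of the state makes the force attractive, and that the force bounds the local size of the perturbation (Lemma~\ref{lem:force}). The force is also the divergence of a stress field, so summation by parts gives exponential decay. The same lemma shows that a contact line feels a positive force per unit length, which is impossible when $f=0$.

Several ingredients are borrowed. The use of the chessboard estimate and FKG on a torus follows \cite{BB,Ve09}. The two-replica representation is Sheffield's cluster swapping \cite{Sh}. Lemma~\ref{lem:tame} adapts De Giorgi's decay argument from elliptic regularity theory.
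\end{remark}

\subsection{Open problems}
\begin{itemize}
\item We obtain no useful rate for the vanishing of $m$ at the transition. For short-range walls in $d=2$, one expects the hyperscaling relation $m^2\asymp f$.
\item Is the free energy analytic throughout the partial wetting regime?
\item Is the wetting transition of the three-dimensional Ising model continuous at all subcritical temperatures? Our argument uses real heights and the absence of bulk fluctuations.
\end{itemize}

\section{Proofs}

Constants $c,C>0$ depend on $d$, $V$ and $\nu$, and further dependence is shown by a subscript. We write $V'$ for the mean of the two one-sided derivatives of $V$. It is odd and nondecreasing, and $|V'(t)|\le C(1+|t|^{p-1})$. Until Section~\ref{sec:field}, the wall is barrier-free. We assume $a<\infty$, so that $w\ge1$ on $[a,\infty)$. The case $a=\infty$ is settled after Lemma~\ref{lem:free}.

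Since $V$ is convex, the model satisfies the FKG inequality on any finite graph and for any single-site measures \cite{KR}: nondecreasing functions are positively correlated. Consequently, the law increases stochastically when frozen heights are raised, or when its density is multiplied by a nondecreasing function. As $0$ is the lowest height, $\mu^0_L$ increases with the box and is dominated by every $\mu_L^b$.

We use two elementary bounds repeatedly. The first is
\begin{equation}\label{eq:elem}
V(t-s)\le V(t'-s)+V(t)\qquad(0\le t'\le t,\ s\ge0).
\end{equation}
The second is the \emph{tree bound}: the partition function in a set $W$ with frozen boundary heights is at most $C^{|W|}$, even if $V$ is replaced by $V/2$. To see this, keep only the edges of a spanning forest rooted on the boundary, and use $\sup_s\int e^{-V(t-s)/2}\nu(dt)<\infty$.

Let $\TT=(\mathbb Z/n\mathbb Z)^d$, with $n$ a power of $2$. We denote by $\PP=\PP_n$ the Gibbs measure on $\TT$ whose single-site measure is $\nu$ restricted to $[0,n]$, and by $Z_n^{\rm per}$ its partition function. Throughout, $n$ is large compared with all other lengths, and constants do not depend on $n$.

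\begin{lemma}\label{lem:free}
The limits $P=\lim|\Lambda_L|^{-1}\log Z_L^0$ and $\sigma=\lim|\Lambda_L|^{-1}\log Z_L^{\fr}$ exist. Moreover:
\begin{enumerate}
\item[(i)] $Z_n^{\rm per}\ge e^{(P-o(1))n^d}$.
\item[(ii)] For $\theta\in(0,1]$, $\int_{[0,n]^\TT}e^{-\theta H}d\ph\le\theta^{-n^d}e^{(\sigma+o(1))n^d}$.
\item[(iii)] There is a function $\omega$, depending only on $d$ and $V$, with $\omega(0)=0$ and $\omega(\delta)=o(\delta)$ as $\delta\downarrow0$, such that for $\delta\in[0,1]$
\[
\liminf_{k\to\infty}|\Lambda_{3k}|^{-1}\log\mu^0_{3k}(\ph\ge\delta k\text{ on }\Lambda_k)\ge\sigma-P-\omega(\delta).
\]
\end{enumerate}
In particular, $f=P-\sigma\ge0$.
\end{lemma}

\begin{proof}
Cut a large box, or the torus, into translates of $\Lambda_\ell$ separated by a connected network of corridors. The corridors occupy a fraction $O(1/\ell)$ of the sites.

Restrict the corridor heights to $[a,a+1]$ and use \eqref{eq:elem} with $t'=0$. This bounds the partition function below by the product of those of the cubes with zero boundary condition, up to a factor $c$ per corridor site. The existence of $P$ and (i) follow.

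For the free model, the partition function of a cube is an even function of the boundary condition, and it is log-concave by Pr\'ekopa's theorem \cite{Pr}. It is therefore maximal at $0$. Integrating the corridor heights with the tree bound gives the existence of $\sigma$, and (ii) for $\theta=1$; on the torus the root contributes a harmless factor $n$. The case $\theta<1$ follows from $\theta V(t)\ge V(\theta t)$ by a change of variables.

We turn to (iii). Let $\Gamma_\ell$ be the free measure in $\Lambda_\ell$ with zero boundary condition. The same change of variables gives $\Gamma_\ell(e^{H/2})\le2^{|\Lambda_\ell|}$, so
\begin{equation}\label{eq:virial}
\sum_e\Gamma_\ell(|\nabla_e\xi|^p)\le C\ell^d.
\end{equation}
Choose $T\ge a+1$ with $\Gamma_\ell(\max|\xi|\le T)\ge1/2$. Let $\xi$ be distributed as $\Gamma_\ell(\,\cdot\mid\max|\xi|\le T)$ in each cube and uniformly on $[-1,1]$ at each corridor site, all independently. Set
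\[
\ph=\xi+\psi+2T,\qquad\psi_x=\delta\min\{k,(2k-|x|)_+\}.
\]
Then $\ph\ge a$ everywhere and $\ph\ge\delta k$ on $\Lambda_k$. By the Gibbs variational inequality, $\log[Z^0_{3k}\,\mu^0_{3k}(\ph\ge\delta k\text{ on }\Lambda_k)]$ is at least the entropy of $\ph$ minus its mean energy.

Each cube contributes at least $\log Z^{\fr}_\ell-\log2$, up to the following corrections. An edge inside the corridors costs $O(1)$, and the outer boundary costs $O_T(k^{d-1})$ in total. An edge from a site $y$ of a cube to a corridor costs an extra $C(1+|\xi_y|^{p-1})$. By \eqref{eq:virial} and H\"older's inequality, these add up to $O(\ell^{d-1/p})$ per cube on average.

It remains to account for $\psi$ on the edges $e$ inside a cube. Write $g=\nabla_e\xi$. Since $\xi$ and $-\xi$ have the same law, convexity bounds the mean extra cost by
\[
\delta\,\Gamma_\ell\bigl(V'(g+\delta)-V'(g-\delta)\bigr).
\]
Fix $R\ge1$ and an endpoint $x$ of $e$. When the neighbors of $x$ are within $2R$ of each other, the conditional density of $\xi_x$ is at most $e^{2dV(2R+1)}$. So the event that all gradients at $x$ are at most $R$ contributes at most $C_R\delta$ to the last expectation. On its complement, the integrand is at most $CR^{-1}\sum_{e'\ni x}|\nabla_{e'}\xi|^p$.

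Use \eqref{eq:virial}, then let $k\to\infty$ and $\ell\to\infty$. This gives (iii) with $\omega(\delta)=C\delta\inf_R(C_R\delta+1/R)$.
\end{proof}

If $w\le1$ and $\eta=0$, then $Z_L^0\le Z_L^{\fr}$, so $f=0$. A wall with $a=\infty$ lies between $(1-\eps)\one_{[T,\infty)}dt$ and the neutral wall, for $T$ large depending on $\eps$, so it also has $f=0$. By FKG, its field dominates that of the neutral wall. Theorem~\ref{thm:deloc} for $a=\infty$ thus follows from the case $a<\infty$.

\subsection{The cost of lifting the interface}\label{sec:lift}

In this subsection $f>0$. We first recall the chessboard estimate for reflections through planes of sites \cite{Bi}, which holds for any symmetric nearest-neighbor interaction.

Let $\ell\le n/2$ be a power of $2$, and cover $\TT$ by the blocks $B=\ell z+\{0,\dots,\ell\}^d$. Let $G\ge0$ be a bounded function of the heights in a block, invariant under the reflections of the block. Write $G_B$ for its copy on $B$, and set $\|G\|=(\EE\prod_BG_B)^{(\ell/n)^d}$. Then, for distinct blocks $B_j$ and such functions $G^j$,
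\[
\EE\prod_jG^j_{B_j}\le\prod_j\|G^j\|.
\]

\begin{lemma}\label{lem:chess}
All moments of $\ph_0$ under $\PP$ are bounded uniformly in $n$. Moreover, there is $c_0>0$ with the following property. For every $\eps>0$ there is $T$ such that, for all large $k$,
\[
\EE\,e^{c_0N_k}\le e^{\eps k^d},\qquad
N_k=\#\{x\in\Lambda_{3k}:\ph_x>T\}+\sum_{e\subset\Lambda_{3k}}|\nabla_e(\ph-T)_+|^p .
\]
\end{lemma}

\begin{proof}
Choose $T'>a$ and $c_1\in(0,2^{-d-1})$ such that
\[
\log w(T')+c_1-\log(1-2^dc_1)\le f/4.
\]
Let $H_B$ be the energy of the edges inside $B$, so that $\sum_BH_B\le2^{d-1}H$. For $T>T'$, define
\[
G^1=\one_{\{\min_B\ph>T'\}}\,e^{c_1(\ell^d+H_B)},\qquad
G^2=\one_{\{\min_B\ph\le T',\ \max_B\ph>T\}}\,e^{c_1(\ell^d+H_B)}.
\]
Parts (i) and (ii) of Lemma~\ref{lem:free} give $\|G^1\|\le e^{-f\ell^d/2}$, for $n$ large independently of $\ell$. On the support of $G^2$ we have $H_B\ge V((T-T')/d\ell)$. The tree bound then gives
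\[
\|G^2\|\le\exp\bigl(C\ell^d-c_1V((T-T')/d\ell)\bigr).
\]
We have $\PP(\ph_0>T)\le\|G^1\|+\|G^2\|$. Taking $\ell\asymp T^{1/(d+2)}$ yields $\PP(\ph_0>T)\le C\exp(-cT^{d/(d+2)})$, which proves the first claim.

A block contributes to $N_k$ only if $\max_B\ph>T$, and then it contributes at most $C(\ell^d+H_B)$. So, for $c_0$ small and independent of $\ell$ and $T$,
\[
e^{c_0N_k}\le\prod_{B\cap\Lambda_{3k}\ne\emptyset}(1+G^1_B+G^2_B).
\]
Given $\ell$, choose $T$ with $\|G^2\|\le1$. Expanding the product gives $\EE\,e^{c_0N_k}\le3^{C(k/\ell)^d}$ for $k\ge\ell$. It suffices to take $\ell$ large.
\end{proof}

For $\psi\ge0$, set $\cE(\psi)=|\operatorname{supp}\psi|+\sum_e|\nabla_e\psi|^p$.

\begin{lemma}\label{lem:lift}
There is $C_1$ such that $\PP(\ph\ge\psi)\ge e^{-C_1\cE(\psi)}$ whenever $0\le\psi\le n-a-1$ and $\operatorname{supp}\psi\ne\TT$.
\end{lemma}

\begin{proof}
Let $W=\operatorname{supp}\psi$, and choose $K$ with $\PP(\ph_0\le K)\ge1/2$. By FKG, $\ph\le K$ on the outer boundary of $W$ with probability at least $2^{-2d|W|}$. Given such boundary heights, the partition function in $W$ is at most $C^{|W|}$. The configurations with $\ph-\psi\in[a,a+1]$ on $W$ have total weight at least $e^{-C\cE(\psi)}$.
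\end{proof}

For heights $b$ on a shell $S=x+S_r$, define $\mathcal I(b)=-\log\PP(\ph\ge b\text{ on }S)$. This is nondecreasing in $b$. By FKG, every nondecreasing $G\ge0$ depending on the heights inside the shell satisfies
\begin{equation}\label{eq:transfer}
\EE(G\mid\ph=b\text{ on }S)\le\EE(G\mid\ph\ge b\text{ on }S)\le e^{\mathcal I(b)}\,\EE G.
\end{equation}
Given $\delta>0$, call $x$ \emph{$k$-tame} if $\mathcal I(\ph|_{x+S_r})\le\delta k^d$ for some $r\in[k,2k)$. Not being $k$-tame is an increasing event. The next lemma says that its cost exceeds that of a shell which is tame at the next scale.

\begin{lemma}\label{lem:tame}
There exist $\delta>0$ and $k_0\ge2$ such that, for $k\ge k_0$ and $n\ge n_0(k)$,
\[
\PP(0\text{ is not $k$-tame})\le\exp(-2^{d+2}\delta k^d).
\]
\end{lemma}

\begin{proof}
Let $A=2^{d+3}/c_0$ and apply Lemma~\ref{lem:chess} with $\eps=2^{d+2}\delta$. This gives
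\[
\PP(N_k>A\delta k^d)\le\exp(-2^{d+2}\delta k^d).
\]
It suffices to show that $N_k\le A\delta k^d$ implies that $0$ is $k$-tame.

Let $v=(\ph-T)_+$ on $\Lambda_{3k}$. For small $\delta$, its support fills at most half of the box. A subset $X$ of a cube with at most half its volume has at least $c|X|^{1-1/d}$ boundary edges within the cube \cite{BL}. Apply this to the level sets of $v^p$ and use H\"older's inequality:
\[
\sum v^p\le C|\operatorname{supp}v|^{p/d}\sum|\nabla v|^p\le C(A\delta)^{p/d}k^pN_k.
\]
Fix an integer $j_0$ and set $h=\lfloor k/4j_0\rfloor$. For $1\le j\le j_0$, let
\[
r_j=k+(4j-2)h,\qquad\chi_j(x)=\bigl(1-\bigl||x|-r_j\bigr|/h\bigr)_+.
\]
No edge meets the supports of two different $\chi_j$. Hence
\[
\sum_j\cE(\chi_jv)\le C\Bigl(N_k+h^{-p}\sum v^p\Bigr)\le CN_k\bigl(1+j_0^p(A\delta)^{p/d}\bigr).
\]
Suppose that $j_0^p(A\delta)^{p/d}\le1$. Then, for some $j$, the function $\psi=\chi_jv+T\one_{S_{r_j}}$ satisfies
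\[
\psi\ge\ph\ \text{ on }S_{r_j},\qquad\cE(\psi)\le C_2A\delta k^d/j_0+C_Tk^{d-1},
\]
where $C_2$ depends only on $d$ and $p$.

Choose first $j_0\ge2C_1C_2A$, then $\delta$ (which fixes $T$), and then $k_0$. Since $\max\psi$ is bounded by a polynomial in $k$, Lemma~\ref{lem:lift} applies for $n\ge n_0(k)$. It gives $\mathcal I(\ph|_{S_{r_j}})\le\delta k^d$.
\end{proof}

\subsection{The force exerted by the wall}

For a bounded function $F$, define
\[
\cF_x(F)=\EE\Bigl[F\sum_{y\sim x}V'(\ph_y-\ph_x)\Bigr].
\]
Under the measure $F\PP$, this is the upward pull of the neighbors of $x$, which is balanced by the attraction of the wall. As $V'$ is odd,
\begin{equation}\label{eq:balance}
\sum_{x\in\TT}\cF_x(F)=0.
\end{equation}
By translation invariance, $\cF_x(1)=0$ for every $x$.

Let $\PP^{x,t}$ be the law of the other heights when $\ph_x$ is frozen at $t$. Let $\rho(t)$ be the corresponding partition function divided by $Z_n^{\rm per}$. Then $\ph_x$ has law $\rho(t)\nu(dt)$ on $[0,n]$.

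The distributional derivative of $w\one_{[0,n]}$ has the form $\pi_+-\pi_-$, with $\pi_+\ge0$ carried by $[0,a]$ and $\pi_-\ge0$ carried by $[a,n]$. This is where the absence of a barrier enters.

We may assume that one of the following holds:
\begin{itemize}
\item[(A)] $\eta>0$. We then set $t_1=0$.
\item[(B)] $\eta=0$ and $w>0$ somewhere in $(0,a)$. We then fix $t_1<t_2=a$ with $\pi_+([0,t_1])>0$ and $\nu([0,t_1])>0$.
\item[(C)] $\eta=0$ and $w$ is not constant on $(a,\infty)$. We then fix $a<t_1<t_2<t_3$ with $\pi_-([t_2,t_3])>0$.
\end{itemize}
Indeed, in the only remaining case $w=\one_{[a,\infty)}$ almost everywhere, and replacing $a$ by $a+1$ gives (B). In all cases $\nu([0,t_1])>0$. We abbreviate $\PP^x=\PP^{x,t_1}$.

\begin{lemma}\label{lem:force}
Let $K>a$ and $q>0$, and assume $\PP(\ph_0\le K)\ge q$. Let $x\sim y$, and let $F$ be a bounded nondecreasing function that does not depend on $\ph_x$. Set $h_{xy}(s)=\EE(F\mid\ph_x=t_1,\ph_y=s)$. Then $\rho(t_1)\le C$ and
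\begin{equation}\label{eq:force}
\EE^x\bigl|h_{xy}(\ph_y)-h_{xy}(t_1)\bigr|\le C\,\cF_x(F).
\end{equation}
The constant depends only on $d,V,\nu,K,q$. The same $t_1$ and $C$ work for all the walls $(1+\eps\one_{[0,K]})\nu$ with $0\le\eps\le1$.
\end{lemma}

\begin{proof}
By \eqref{eq:elem}, $\rho(t)\ge e^{-2dV(t)}\rho(t_1)$ for $t\ge t_1$. Since $\int\rho\,d\nu=1$, this gives $\rho(t_1)\le C$.

By FKG, all neighbors of the pair $\{x,y\}$ have height at most $K$ with probability at least $q^{4d}$. On this event, the conditional density of $(\ph_x,\ph_y)$ with respect to $\nu\otimes\nu$ is bounded below on compact sets. Hence $\rho$ is bounded below on compact sets, and for every fixed $s_1$,
\begin{equation}\label{eq:fe}
\PP^x(\ph_y\le t_1)\ge c,\qquad\PP^x(\ph_y\ge s_1)\ge c.
\end{equation}

The function $g(t)=\EE^{x,t}F$ is nondecreasing by FKG. The product $g\rho$ is locally Lipschitz, with derivative $\rho(t)\,\EE^{x,t}[F\sum_{z\sim x}V'(\ph_z-t)]$ almost everywhere. Set $Q=\sum_{z\sim x}V'(\ph_z)$. Integration by parts gives
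\[
\cF_x(F)=\int g\rho\,d\pi_--\int g\rho\,d\pi_++\eta\rho(0)\,\EE^{x,0}[FQ].
\]
Subtract $g(a)\cF_x(1)=0$, and recall that $a=0$ if $\eta>0$:
\begin{equation}\label{eq:three}
\cF_x(F)=\int(g-g(a))\rho\,d\pi_-+\int(g(a)-g)\rho\,d\pi_++\eta\rho(0)\Cov^{x,0}(F,Q).
\end{equation}
All three terms are nonnegative.

We claim that
\begin{equation}\label{eq:covr}
\cF_x(F)\ge c\Cov^x(F,r(\ph_y))
\end{equation}
for a fixed nondecreasing function $r$ with $r(s_1)>r(t_1)$ for some $s_1>t_1$.

In case (A), take $r=\min(V',1)$. As $Q-r(\ph_y)$ is nondecreasing, \eqref{eq:covr} follows from the last term of \eqref{eq:three} and FKG.

In cases (B) and (C), the second and the first term, respectively, give $\cF_x(F)\ge c\,(g(t_2)-g(t_1))$. The function $R(s)=e^{V(t_1-s)-V(t_2-s)}$ is nondecreasing, with $R(t_1)\le1<R(s_1)$ for large $s_1$. Take $r=\min(R,2)$. The density of $\PP^{x,t_2}$ with respect to $\PP^x$ is proportional to $\prod_{z\sim x}R(\ph_z)$, which is $r(\ph_y)$ times a nondecreasing function. By FKG,
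\[
g(t_2)-g(t_1)\ge\frac{\EE^x[F\,r(\ph_y)]}{\EE^x r(\ph_y)}-\EE^xF\ge\tfrac12\Cov^x(F,r(\ph_y)).
\]
This proves \eqref{eq:covr}.

Write $h=h_{xy}$, which is nondecreasing. Let $X,X'$ be independent copies of $\ph_y$ under $\PP^x$. Then
\begin{align*}
\Cov^x(F,r(\ph_y))&=E\bigl[(h(X)-h(X'))(r(X)-r(X'));\,X>X'\bigr]\\
&\ge c\,E\bigl[h(X)-h(X');\,X\ge s_1,\ X'\le t_1\bigr]\\
&\ge c\,E\bigl[|h(X)-h(t_1)|;\,X\notin(t_1,s_1)\bigr].
\end{align*}
In the last step we inserted $h(t_1)$ and used \eqref{eq:fe}. For $X\in(t_1,s_1)$ we have $0\le h(X)-h(t_1)\le h(s_1)-h(t_1)$. By \eqref{eq:fe}, this is at most $C$ times the last expectation. This proves \eqref{eq:force}.

Finally, multiplying $\nu$ by $1+\eps\one_{[0,K]}$ keeps it barrier-free with the same $a$. It changes $\nu$ by a factor at most $2$, and it can only increase $\pi_\pm$ and $\eta$. The constants are therefore uniform in $\eps$.
\end{proof}

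Since $\Cov^x(F,\theta(\ph_y))=\Cov^x(h_{xy}(\ph_y),\theta(\ph_y))$, the lemma implies that
\begin{equation}\label{eq:theta}
|\Cov^x(F,\theta(\ph_y))|\le C\,\cF_x(F)\qquad\text{for all $\theta$ with }|\theta|\le1.
\end{equation}

\subsection{Exponential mixing: proof of Theorem~\ref{thm:mix}}\label{sec:mix}

Assume $f>0$. By Lemma~\ref{lem:chess}, the hypothesis of Lemma~\ref{lem:force} holds uniformly in $n$. We may assume that $L$ is large, and we take $n\ge n_0(L)$.

Let $\PP^-$ be the torus measure with the heights outside $\Lambda_L$ frozen at $0$, and let
\[
\PP^+=\PP(\,\cdot\mid\ph\ge\gamma L\text{ on }S_{L+1}).
\]
Lemma~\ref{lem:lift}, applied to $\psi_x=(\gamma L-||x|-L-1|)_+$, gives
\begin{equation}\label{eq:top}
\PP^+\le e^{C\gamma L^d}\,\PP\qquad(L\ge1/\gamma).
\end{equation}
We treat the pairs $(\PP^\flat,\PP^\sharp)=(\PP^-,\PP)$ and $(\PP,\PP^+)$ together.

In both cases, one measure is $\PP$. As far as the heights in $\Lambda_L$ are concerned, the other is $F\PP$ for a monotone $F$ that does not depend on the heights in $\Lambda_{L-1}$. For $\PP^+$ this is clear, and $F$ is nondecreasing. For $\PP^-$, the function $1/F$ is proportional to the integral over the outer heights of the outer Gibbs weight times
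\[
\prod_{y\in\Lambda_L,\ z\notin\Lambda_L,\ y\sim z}e^{V(\ph_y)-V(\ph_y-\ph_z)}.
\]
This product is nondecreasing in each $\ph_y$ because $\ph_z\ge0$, so $F$ is nonincreasing.

Define the antisymmetric field
\[
J_{xy}=\EE^\sharp V'(\ph_y-\ph_x)-\EE^\flat V'(\ph_y-\ph_x).
\]
For $x\in\Lambda_{L-1}$ we have $\sum_{y\sim x}J_{xy}=\cF_x(\pm F)$, where the sign makes $\pm F$ nondecreasing.

\subsubsection{Cluster swapping}

Let $\ph^\flat$ and $\ph^\sharp$ be independent samples of the two measures, and set $D=\ph^\sharp-\ph^\flat$. Given these, declare edges open independently. An edge $xy$ is closed if $D_xD_y\le0$. Otherwise it is open with probability $1-e^{-\Delta_{xy}}$, where
\[
\Delta_{xy}=V(\ph^\sharp_x-\ph^\flat_y)+V(\ph^\flat_x-\ph^\sharp_y)-V(\ph^\sharp_x-\ph^\sharp_y)-V(\ph^\flat_x-\ph^\flat_y)\ge0.
\]
Denote the joint law by $\bP$.

Write $\overline\ph$ and $\underline\ph$ for the pointwise maximum and minimum of the two replicas. In the joint density, a closed edge always has weight $\exp(-V(\overline\ph_x-\underline\ph_y)-V(\underline\ph_x-\overline\ph_y))$. This is unchanged if the replicas are exchanged at either endpoint. The weight of an open edge is unchanged if they are exchanged at both endpoints.

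In the first case, call $z$ a \emph{source} if $z\notin\Lambda_L$ and $\ph^\sharp_z>0$. In the second, call $z$ a source if $z\in S_{L+1}$ and $\ph^\flat_z<\gamma L$. Let $\cC$ be the set of sites joined to a source by an open path. Then $D>0$ on $\cC$.

At each site, the joint reference measure, restricted to the values for which the site is not a source, is symmetric in the two replicas. Therefore \emph{exchanging the replicas outside $\cC$ preserves $\bP$ and leaves $\cC$ unchanged}. For a function $G$ of the heights in a set $X$, it follows that
\begin{equation}\label{eq:swap}
\EE^\sharp G-\EE^\flat G=\bE\bigl[G(\ph^\sharp)-G(\ph^\flat);\ X\cap\cC\ne\emptyset\bigr].
\end{equation}
Our goal is to bound $u(x)=\bP(x\in\cC)$. Fix a level $M\ge1$, to be chosen later.

\subsubsection{Bounded heights}

Let $x\in\Lambda_{L-1}$. We claim that
\begin{equation}\label{eq:good}
\bP\bigl(x\in\cC,\ \overline\ph\le M\text{ at $x$ and its neighbors}\bigr)\le C_M\sum_{y\sim x}J_{xy}.
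\end{equation}
Let $\cC_x$ be the set of sites joined to a source by an open path avoiding $x$. Let $E_x$ be the event that $\overline\ph\le M$ at the neighbors of $x$.

If $x\in\cC$, then some edge $xy$ with $y\in\cC_x$ is open. Given the heights, this edge is independent of $\cC_x$. When the four heights are at most $M$, it is open with probability at most $C_M|D_y|$. So the left side of \eqref{eq:good} is at most $C_M\sum_{y\sim x}A_y$, where
\[
A_y=\bE[D_y;\ y\in\cC_x,\ E_x].
\]

Now freeze both replicas at $t_1$ at the site $x$, and call the resulting joint law $\bP^x$. The edges at $x$ are then closed, and \eqref{eq:swap} remains valid. With $\theta(s)=\min(s/M,1)$, it gives
\[
\EE^{\sharp,x}\theta(\ph_y)-\EE^{\flat,x}\theta(\ph_y)
=\bE^x\bigl[\theta(\ph_y^\sharp)-\theta(\ph_y^\flat);\,y\in\cC_x\bigr]
\ge\frac{c_MA_y}{\rho^\sharp(t_1)\rho^\flat(t_1)}.
\]
Here $\rho^\sharp$ and $\rho^\flat$ are the densities of $\ph_x$ under the two measures. The inequality holds because, on $E_x$, the conditional density of $\ph_x$ at $t_1$ is at least $c_M$ in each replica.

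One of $\rho^\sharp(t_1)$, $\rho^\flat(t_1)$ equals $\rho(t_1)$, and the other equals $\rho(t_1)\EE^xF$. The left side equals $|\Cov^x(F,\theta(\ph_y))|/\EE^xF$. Hence
\[
A_y\le C_M\,\rho(t_1)^2\,|\Cov^x(F,\theta(\ph_y))|,
\]
and \eqref{eq:good} follows from \eqref{eq:theta} applied to $\pm F$.

\subsubsection{Large heights}

Set
\[
\Phi(t)=(1+t)^p\one_{\{t>M\}},\qquad
\eps_M=\sup_n\bigl(\EE\,\Phi(\ph_0)^2\bigr)^{1/2},\qquad
\bar u(x)=\sum_{z\in\Lambda_L}e^{-2|z-x|}u(z).
\]
By Lemma~\ref{lem:chess}, $\eps_M\to0$ as $M\to\infty$. Let $\ph$ be either replica, let $x\in\Lambda_{L/2+1}$, and let $y$ be equal or adjacent to $x$. We claim that, if $\gamma$ is small enough,
\begin{equation}\label{eq:bad}
\bE[\Phi(\ph_y);\,x\in\cC]\le C\eps_M\,\bar u(x)+Ce^{-cL^d},
\end{equation}
with constants independent of $M$.

Consider the scales $k=2^jk_0\le L/8$, and let $k_*$ be the largest one. Decompose according to the smallest scale $k$ at which $x$ is $k$-tame for $\ph$. For $k=k_0$, let $G_k=\Phi(\ph_y)$. For $k>k_0$, let $G_k=\Phi(\ph_y)\one_{\{x\text{ not $(k/2)$-tame}\}}$. These functions are nondecreasing. By the Cauchy--Schwarz inequality and Lemma~\ref{lem:tame},
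\[
\EE\,G_{k_0}\le\eps_M,\qquad\EE\,G_k\le\eps_Me^{-2\delta k^d}\quad(k>k_0).
\]
Suppose that $x$ is $k$-tame with radius $r\in[k,2k)$, and that $x\in\cC$. Then a source is joined to $x+S_r$ by open edges that do not touch $x+\Lambda_{r-1}$. This event has probability at most $\sum_{z\in x+S_r}u(z)$.

Condition on the heights of both replicas outside $x+\Lambda_{r-1}$, and on the edges that do not touch this box. This determines the event above, as well as the cost $\mathcal I$ of the shell. Inside the box, $\ph$ has the Gibbs distribution given its heights on the shell. By \eqref{eq:transfer}, the scale $k$ contributes at most
\[
e^{\delta k^d}\,\EE\,G_k\sum_{k\le|z-x|<2k}u(z).
\]
Since $d\ge2$, the sum over $k$ is at most $C\eps_M\bar u(x)$.

If $x$ is tame at no scale, then it is not $k_*$-tame. Both replicas are stochastically dominated by $\PP^+$. By \eqref{eq:top} and Lemma~\ref{lem:tame}, this case contributes at most $C\exp(C\gamma L^d-2^{d+1}\delta k_*^d)$. As $k_*\ge L/16$, we obtain \eqref{eq:bad} for small $\gamma$.

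\subsubsection{Conclusion}

Let $x\in\Lambda_{L/2}$. Adding \eqref{eq:good} and \eqref{eq:bad} gives
\begin{equation}\label{eq:one}
u(x)\le C_M\sum_{y\sim x}J_{xy}+C\eps_M\bar u(x)+Ce^{-cL^d}.
\end{equation}
Also, $|V'(\ph_y-\ph_x)|\le C_M+C\Phi(\ph_x)+C\Phi(\ph_y)$. So \eqref{eq:swap} and \eqref{eq:bad} give
\begin{equation}\label{eq:two}
|J_{xy}|\le C_M\bar u(x)+Ce^{-cL^d}.
\end{equation}
For $m\in(0,1]$, set
\[
\Sigma=\sum_{x\in\Lambda_L}e^{-m|x|}u(x),\qquad\zeta_x=(e^{-m|x|}-e^{-mL/2})_+.
\]
Then $\sum_xe^{-m|x|}\bar u(x)\le C\Sigma$, and $|\zeta_x-\zeta_y|\le Cm\,e^{-m|x|}$ for $x\sim y$. Multiply \eqref{eq:one} by $\zeta_x$ and sum over $x$. By antisymmetry,
\[
\sum_x\zeta_x\sum_{y\sim x}J_{xy}=\sum_{\{x,y\}}(\zeta_x-\zeta_y)J_{xy}.
\]
Using \eqref{eq:two}, we obtain
\[
\Sigma\le(C_Mm+C\eps_M)\,\Sigma+C_ML^d\bigl(e^{-mL/2}+e^{-cL^d}\bigr).
\]
Choose $M$ large, and then $m$ small, so that the coefficient of $\Sigma$ on the right is at most $1/2$. Then $\sum_{x\in\Lambda_{L/4}}u(x)\le CL^de^{-mL/4}$. After decreasing $m$,
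\begin{equation}\label{eq:main}
\bP(\cC\cap\Lambda_{L/4}\ne\emptyset)\le Ce^{-mL}.
\end{equation}

As $n\to\infty$, the restriction of $\PP^-$ to $\Lambda_L$ converges to $\mu^0_L$ in total variation. By \eqref{eq:swap} and \eqref{eq:main}, the measures $\PP_n$ are thus Cauchy in total variation on every finite set. Their limit $\mu$ is a translation-invariant Gibbs measure. It has finite moments by Lemma~\ref{lem:chess}, and it satisfies (i).

For the pair $(\PP^-,\PP)$, the exchange outside $\cC$ does not change $\ph^\sharp$ outside $\Lambda_L$. Since the replicas are independent,
\begin{equation}\label{eq:torusmix}
|\EE[GG']-\EE^-[G]\,\EE[G']|\le Ce^{-mL}.
\end{equation}
This gives the first bound in (ii). The bound on covariances follows by FKG and truncation of the heights, after decreasing $m$.

Finally, let $G$ be nondecreasing and $b\le\gamma L$. By FKG and \eqref{eq:main},
\[
\mu^0_L(G)\le\mu^b_L(G)\le\liminf_{n}\EE^+G\le\mu(G)+Ce^{-mL}.
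\]
This is the bound in (iii). Uniqueness follows by conditioning on the heights outside $\Lambda_L$ and letting $L\to\infty$. The measure $\mu$ itself has sublinear growth, by the Borel--Cantelli lemma. \qed

\subsection{Delocalization: proof of Theorem~\ref{thm:deloc}}

The probability $\mu^0_L(\ph_0\le K)$ is nonincreasing in $L$. Suppose that $f(\nu)=0$, but that this probability stays above some $q>0$, for some $K>a$. By monotonicity in the volume, $\mu_L^0(\ph_x\le K)\ge q$ for all $L$ and all $x\in\Lambda_L$.

For $\eps\in(0,1]$, consider the barrier-free wall $\nu^\eps=(1+\eps\one_{[0,K]})\nu$. Jensen's inequality and the trivial upper bound give
\begin{equation}\label{eq:feps}
q\log(1+\eps)\le f(\nu^\eps)\le\log(1+\eps).
\end{equation}
So Theorem~\ref{thm:mix} applies to $\nu^\eps$. We shall show that $f(\nu^\eps)$ is bounded below uniformly in $\eps$, which contradicts \eqref{eq:feps}.

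Let $\PP$ be the torus measure for $\nu^\eps$. By FKG, the field with wall $\nu^\eps$ is stochastically lower than the field with wall $\nu$. Theorem~\ref{thm:mix} then gives $\PP(\ph_0\le K)\ge q/2$ for large $n$. Thus Lemma~\ref{lem:force} holds with a constant independent of $\eps$.

Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. Set $t_*=a+t_1+1$. For $t\in[t_*,k]$, define
\[
F_t=\prod_{z\in\Lambda_k}\chi(\ph_z-t),\qquad Y(t)=\EE F_t.
\]
For $z\in\Lambda_k$, the function $F_t$ vanishes when $\ph_z\le a$. Integration by parts in $\ph_z$ therefore gives
\[
\EE\Bigl[\frac{\partial F_t}{\partial\ph_z}\Bigr]+\cF_z(F_t)=\int\EE^{z,s}[F_t]\,\rho(s)\,\pi_-(ds)\ge0.
\]
Summing over $z\in\Lambda_k$ and using \eqref{eq:balance},
\begin{equation}\label{eq:Y}
-Y'(t)\ge\sum_{x\notin\Lambda_k}\cF_x(F_t).
\end{equation}
Every term on the right is nonnegative by Lemma~\ref{lem:force}.

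We bound this sum below along rays. Take $x_0\in\Lambda_k$ with first coordinate $k$. Set $x_j=x_0+je_1$ and $g_j=\EE^{x_j}F_t$. For $j\ge1$, Lemma~\ref{lem:force} gives
\[
|g_j-h_{x_jx_{j\pm1}}(t_1)|\le C\,\cF_{x_j}(F_t).
\]
By definition, $h_{xy}(t_1)=h_{yx}(t_1)$. Moreover $h_{x_1x_0}(t_1)=0$, because $F_t$ vanishes when $\ph_{x_0}=t_1$. Telescoping gives, for every $R$,
\[
g_R\le C\sum_{j=1}^R\cF_{x_j}(F_t).
\]
On the other hand, $g_R\ge\EE(F_t\mid\ph_{x_R}\le t_1)$ by monotonicity. By \eqref{eq:torusmix}, the right side is at least $Y(t)/2$ once $R$, and then $n$, are large enough, depending on $k$ and $\eps$. This holds uniformly in $t$, since $Y(t)\ge Y(k)$ is bounded below by Lemma~\ref{lem:lift}.

There are $(2k+1)^{d-1}$ disjoint rays. So \eqref{eq:Y} yields
\[
-Y'(t)\ge c_*k^{d-1}Y(t),
\]
with $c_*>0$ independent of $\eps$ and $k$. Hence, for $\delta\in(0,1)$ and large $k$,
\[
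\PP(\ph\ge\delta k\text{ on }\Lambda_k)\le Y(\delta k-1)\le\exp\bigl(-c_*(\delta k-1-t_*)k^{d-1}\bigr).
\]
Letting $n\to\infty$ and using FKG, the same bound holds for the measure $\mu^0_{3k}$ with wall $\nu^\eps$. Comparison with Lemma~\ref{lem:free}(iii) gives
\[
f(\nu^\eps)\ge6^{-d}c_*\delta-\omega(\delta).
\]
For small $\delta$ the right side is positive, and it does not depend on $\eps$. This is the desired contradiction.

A Gibbs measure would dominate every $\mu^0_L$, so none exists. \qed

\subsection{The transition: proof of Corollary~\ref{cor}}

The function $s\mapsto f(\nu_s)$ is nondecreasing and Lipschitz, so $f(\nu_{s_c})=0$. For fixed $L$,
\[
\limsup_{s\downarrow s_c}\mu_s(\ph_0\le K)\le\lim_{s\downarrow s_c}\mu^0_{L,s}(\ph_0\le K)=\mu^0_{L,s_c}(\ph_0\le K).
\]
Theorem~\ref{thm:deloc} now gives (i).

Let $\varrho(s)=\lim_L\mu^0_{L,s}(\Theta(\ph_0))$. It vanishes for $s\le s_c$, and it equals $\mu_s(\Theta(\ph_0))$ for $s>s_c$. By monotonicity in the volume, the $s$-derivative of $|\Lambda_L|^{-1}\log Z_L^0$ converges boundedly to $\varrho(s)$. So $f(\nu_s)$ is a primitive of $\varrho$.

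The function $\varrho$ is a decreasing limit of continuous nondecreasing functions, so it is right-continuous. Now let $s'\uparrow s>s_c$. The measures $\mu_{s'}$ decrease to a translation-invariant Gibbs measure for $\nu_s$ with finite moments. By Theorem~\ref{thm:mix}(iii), this limit is $\mu_s$. The conditional expectation of $\Theta(\ph_0)$ given the neighboring heights is bounded, and continuous in these heights and in $s$. So $\varrho$ is also left-continuous, which proves (ii).

For (iii), suppose that the sums stay bounded along a sequence $s\downarrow s_c$. Then the laws of $\ph-\mu_s(\ph_0)$ are tight, while $\mu_s(\ph_0)\to\infty$. Any limit $\bar\mu$ is a positively correlated Gibbs measure for the model without a wall. By Hoeffding's formula for covariances and Fatou's lemma, $\sum_x\Cov_{\bar\mu}(\ph_0,\ph_x)<\infty$.

Integration by parts gives
\[
\Cov_{\bar\mu}\Bigl(\ph_0,\sum_{y\sim x}V'(\ph_x-\ph_y)\Bigr)=\one_{\{x=0\}}.
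\]
If $\kappa$ is the Lipschitz constant of $V'$, then $\kappa\ph_x-V'(\ph_x-\ph_y)$ is nondecreasing. Summing over $x\in\Lambda_R$ and using positive correlations,
\[
1=\sum_{x\in\Lambda_R,\ y\notin\Lambda_R,\ x\sim y}\Cov_{\bar\mu}\bigl(\ph_0,V'(\ph_x-\ph_y)\bigr)\le d\kappa\sum_{x\in S_R}\Cov_{\bar\mu}(\ph_0,\ph_x).
\]
The right side tends to $0$ as $R\to\infty$, a contradiction. \qed

\subsection{Away from coexistence: proof of Theorem~\ref{thm:field}}\label{sec:field}

Lemma~\ref{lem:force} uses only the monotonicity property and the positivity of the density on $(a,\infty)$, so it is unchanged. In Section~\ref{sec:lift}, add $\sum_{x\in B}\ph_x$ to $H_B$, add $\sum_{x\in\Lambda_{3k}}(\ph_x-T)_+$ to $N_k$, and add $\sum_x\psi_x$ to $\cE(\psi)$. The three lemmas then remain true, for the following reasons.
\begin{itemize}
\item In Lemma~\ref{lem:chess}, take $c_1<2^{-d-2}\min(\lambda,1)$. Each site above $T'$ still carries a factor $e^{-\lambda T'/2}$. The tree bound and the trivial bound $Z_n^{\rm per}\ge c^{n^d}$ give $\|G^1\|\le e^{-\ell^d}$ for large $T'$, so Lemma~\ref{lem:free} is not needed. The bound on $\|G^2\|$ is unchanged.
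\item In Lemma~\ref{lem:lift}, replace $a$ by a level above which $w\ge1/2$. The potential costs an extra $\lambda\sum_x\psi_x+C|W|$, which is at most $C\cE(\psi)$.
\item In Lemma~\ref{lem:tame}, the new terms satisfy $\sum_j\sum_x\chi_j(x)v_x\le N_k$.
\end{itemize}
A tent function of height $\gamma\sqrt L$ and slope $1$ around $S_{L+1}$ has $\cE\le C\gamma L^d$ for large $L$. So \eqref{eq:top} holds with $\gamma\sqrt L$ in the definition of $\PP^+$, and Section~\ref{sec:mix} applies with this single change.

The resulting measure is monotone in $\lambda$. Its one-sided limits at $\lambda\in I$ are translation-invariant Gibbs measures with finite moments of all orders. Their heights are therefore $o(\sqrt{|x|})$ almost surely, and uniqueness gives continuity in $\lambda$. \qed

\begin{thebibliography}{99}
\bibitem{Bi} M.~Biskup. Reflection positivity and phase transitions in lattice spin models. In \emph{Methods of Contemporary Mathematical Statistical Physics}, Lecture Notes in Math. 1970, 1--86. Springer, 2009.
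\bibitem{BL} B.~Bollob\'as and I.~Leader. Edge-isoperimetric inequalities in the grid. \emph{Combinatorica} 11:299--314, 1991.
\bibitem{BB} E.~Bolthausen and D.~Brydges. Localization and decay of correlations for a pinned lattice free field in dimension two. \emph{IMS Lecture Notes Monogr. Ser.} 36:134--149, 2001.
\bibitem{BDZ} E.~Bolthausen, J.-D.~Deuschel and O.~Zeitouni. Absence of a wetting transition for a pinned harmonic crystal in dimensions three and larger. \emph{J. Math. Phys.} 41:1211--1223, 2000.
\bibitem{BHL} E.~Br\'ezin, B.~I.~Halperin and S.~Leibler. Critical wetting in three dimensions. \emph{Phys. Rev. Lett.} 50:1387, 1983.
\bibitem{CV} P.~Caputo and Y.~Velenik. A note on wetting transition for gradient fields. \emph{Stochastic Process. Appl.} 87:107--113, 2000.
\bibitem{CM} L.~Coquille and P.~Mi{\l}o\'s. Note on Bolthausen--Deuschel--Zeitouni's paper on the absence of a wetting transition for a pinned harmonic crystal in dimensions three and larger. arXiv:1703.01479.
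\bibitem{DGZ} J.-D.~Deuschel, G.~Giacomin and L.~Zambotti. Scaling limits of equilibrium wetting models in $(1+1)$-dimension. \emph{Probab. Theory Related Fields} 132:471--500, 2005.
\bibitem{DV} J.-D.~Deuschel and Y.~Velenik. Non-Gaussian surface pinned by a weak potential. \emph{Probab. Theory Related Fields} 116:359--377, 2000.
\bibitem{Di} S.~Dietrich. Wetting phenomena. In \emph{Phase Transitions and Critical Phenomena}, vol.~12. Academic Press, 1988.
\bibitem{FH} D.~S.~Fisher and D.~A.~Huse. Wetting transitions: a functional renormalization-group approach. \emph{Phys. Rev. B} 32:247, 1985.
\bibitem{FJ} M.~E.~Fisher and A.~J.~Jin. Is short-range ``critical'' wetting a first-order transition? \emph{Phys. Rev. Lett.} 69:792, 1992.
\bibitem{GL} G.~Giacomin and H.~Lacoin. Disorder and wetting transition: the pinned harmonic crystal in dimension three or larger. \emph{Ann. Appl. Probab.} 28:577--606, 2018.
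\bibitem{IV} D.~Ioffe and Y.~Velenik. A note on the decay of correlations under $\delta$-pinning. \emph{Probab. Theory Related Fields} 116:379--389, 2000.
\bibitem{KR} S.~Karlin and Y.~Rinott. Classes of orderings of measures and related correlation inequalities. I. \emph{J. Multivariate Anal.} 10:467--498, 1980.
\bibitem{La} H.~Lacoin. Wetting and layering for Solid-on-Solid II: layering transitions, Gibbs states, and regularity of the free energy. \emph{J. \'Ec. polytech. Math.} 7, 2020.
\bibitem{MP} M.~Mihailescu and R.~Peled. Entropic repulsion to the middle layer. arXiv:2609.07578.
\bibitem{MW} L.~V.~Mikheev and J.~D.~Weeks. Sum rules for interface Hamiltonians. \emph{Physica A} 177:495, 1991.
\bibitem{Pr} A.~Pr\'ekopa. On logarithmic concave measures and functions. \emph{Acta Sci. Math. (Szeged)} 34:335--343, 1973.
\bibitem{Sh} S.~Sheffield. Random surfaces. \emph{Ast\'erisque} 304, 2005.
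\bibitem{Ve04} Y.~Velenik. Entropic repulsion of an interface in an external field. \emph{Probab. Theory Related Fields} 129:83--112, 2004.
\bibitem{Ve09} Y.~Velenik. Wetting of gradient fields: pathwise estimates. \emph{Probab. Theory Related Fields} 143, 2009. arXiv:0706.1632.
\end{thebibliography}

\end{document}
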